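\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=2.3cm,right=2.3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=purple]{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ff}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\bL}{\mathbf L}
\newcommand{\vv}{\mathsf v}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\sse}{\subset}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\tr}{tr}
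\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Spectral Curves and the Thomas--Yau Conjecture]{Spectral Curves and the Thomas--Yau Conjecture\\ in Cotangent Bundles of Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Floer-theoretic form of the Thomas--Yau conjecture in the cotangent bundle of a closed Riemann surface of genus at least two. After a generic small flux deformation, every closed embedded Lagrangian surface with vanishing Maslov class is isomorphic in the Fukaya category to a unique smooth spectral curve, and hence to an embedded special Lagrangian. First, we show that Family Floer theory attaches to any such Lagrangian, exact or not, a non-Archimedean Darboux chart in the character variety. Second, we use the non-abelian Hodge correspondence to show that the charts of spectral curves asymptotically fill the volume of the character variety, which leaves no room for other charts. Finally, we deduce a Dirichlet principle for Betti Lagrangians.
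\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This article asks how far a real Lagrangian surface in a cotangent bundle can be from a holomorphic spectral curve. Over a closed Riemann surface $C$ of genus $g\geq2$, we prove that generically Floer theory sees no difference between the two. Since spectral curves are special Lagrangian, this is an existence theorem of the kind predicted by Thomas and Yau. It holds in every degree, with no hypothesis of symmetry, of smallness, or on the isotopy class of the Lagrangian. The proof uses no geometric flow: it compares two volumes in the character variety of $C$.

\subsection{Scientific context}
Gaiotto, Moore and Neitzke \cite{GMN} used spectral networks to turn rank one local systems on a spectral curve $\Sigma\sse T^*C$ into rank $n$ local systems on $C$, and argued that the resulting map gives Darboux coordinates. For exact curves over punctured surfaces, this map is computed by Floer theory with the cotangent fibers. That was shown by Nho \cite{Nho} in rank two and by Casals and Nho \cite{CN} in every rank; see also \cite{HTY}. The article \cite{CN} moreover replaces spectral curves by a much larger class of real Lagrangian branched covers, the Betti Lagrangians. It leads to two questions. The first, raised after \cite[Theorem 3]{CN}, concerns Family Floer theory for Lagrangians that are not exact. The second is whether real Lagrangians give Floer-theoretic objects that holomorphic curves do not.

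The second question is a case of the Thomas--Yau conjecture \cite{TY}. In the form given to it by Joyce \cite{Joyce}, the conjecture says that a stable object of the Fukaya category of a Calabi--Yau manifold is isomorphic to a special Lagrangian, possibly singular. A neighborhood of the zero section of $T^*C$ carries a hyperk\"ahler metric \cite{Feix}, and after dilating the fibers this neighborhood contains any given compact set. Spectral curves are special Lagrangian for this metric and the standard symplectic form.

Uniqueness in the Thomas--Yau conjecture goes back to \cite{TY}. Existence is known for flat surfaces \cite{HKK} and for circle-invariant Lagrangians in Gibbons--Hawking spaces \cite{LO}, and a general variational program is developed in \cite{Li}. For $T^*C$, the case of degree one reduces to the Hodge theorem, and the theorem of Hubbard and Masur \cite{HM} is a classical analogue in degree two. In higher degree, the closest work is that of Katzarkov, Noll, Pandit and Simpson \cite{KNPS}, who attach a spectral curve to an equivariant harmonic map into a building; see also \cite{HKKP}. That curve may be singular or non-reduced, and it is not related there to a given Lagrangian. We know of no earlier existence theorem for arbitrary graded Lagrangians in $T^*C$.

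\subsection{Main results}
Let $\la$ be the Liouville form of $T^*C$ and let $L\sse T^*C$ be a closed connected embedded Lagrangian with vanishing Maslov class. Its \emph{Liouville class} is $\xi_L=[\la|_L]\in H^1(L,\R)$. Each class $\xi$ near $\xi_L$ is the Liouville class of a nearby Lagrangian $L_\xi$, the \emph{flux deformation} of $L$. The Fukaya category is taken over the Novikov field $\La$. A \emph{brane} on $L$ includes a rank one unitary local system and an almost complex structure for which $L$ bounds no holomorphic disks; see Section \ref{ssec:branes}. We fix such a structure for $L$ and transport it to each $L_\xi$.

\medskip
{\bf A.} Our main result reads as follows.

\begin{theo}[Thomas--Yau for $T^*C$]\label{thm:TY}
Let $L\sse T^*C$ be a closed connected embedded Lagrangian with vanishing Maslov class. Then $L$, suitably oriented, has degree $n\geq1$ over $C$. There are a neighborhood $U$ of $\xi_L$ and an open subset $U^\circ\sse U$ of full measure such that, for every $\xi\in U^\circ$:
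\begin{enumerate}
\item[(i)] There is a smooth spectral curve $\Sigma_\xi$ of degree $n$ such that every brane on $L_\xi$ is isomorphic, in the Fukaya category, to a brane on $\Sigma_\xi$.
\item[(ii)] No brane on $L_\xi$ is isomorphic to a brane on a different smooth spectral curve.
\item[(iii)] The curve $\Sigma_\xi$ depends continuously on $\xi$. There is an isomorphism $H_1(\Sigma_\xi,\Z)\cong H_1(L,\Z)$ which preserves the intersection pairings and matches $\xi$ with the Liouville class of $\Sigma_\xi$.
\end{enumerate}
\end{theo}

No stability hypothesis appears in Theorem \ref{thm:TY}, because stability turns out to be automatic for generic flux. Some condition on the flux is to be expected: the surgery of two holomorphic sections should represent an extension of two rank one local systems, which is only semistable.

\medskip
{\bf B.} The first ingredient concerns the Family Floer functor $\ff$, which sends a brane to its Floer cohomology with the cotangent fibers. A class $\xi$ is called \emph{irrational} if it is injective on $H_1(L,\Z)$.

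\begin{theo}[Floer charts are Darboux]\label{thm:darboux}
Let $L$ be as in Theorem \ref{thm:TY}. For every brane on $L$, its image under $\ff$ is concentrated in a single degree, where it is a local system of rank $n$. Near each irrational $\xi\in U$, these local systems form an analytic family over the torus with character lattice $H_1(L,\Z)$. This family is absolutely irreducible at $\xi$, and it pulls back the Goldman form to the form given by the intersection pairing of $L$.
\end{theo}

Thus the Darboux property expected in \cite{GMN} holds for all graded Lagrangians, whether or not they are branched covers.

\medskip
{\bf C.} The second ingredient is a volume count. By Theorem \ref{thm:darboux}, each Lagrangian determines a region near infinity in the complex character variety, whose volume is known. The non-abelian Hodge correspondence bounds the volume of the set of representations of given harmonic energy. We show that the regions coming from smooth spectral curves asymptotically attain this bound. The region of $L$ must therefore overlap them, and Theorem \ref{thm:TY} follows. The same count gives a variational statement. For a Betti Lagrangian $L$ with local sheets $\alpha_1,\dots,\alpha_n$, set $E(L)=\int_C\sum_i|\alpha_i|^2$.

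\begin{theo}[Dirichlet principle]\label{thm:dirichlet}
If $\xi\in U^\circ$ and $L_\xi$ is a Betti Lagrangian, then $E(\Sigma_\xi)\leq E(L_\xi)$. Every smooth spectral curve minimizes $E$ among the Betti Lagrangians Hamiltonian isotopic to it.
\end{theo}

Several ideas in the proofs are borrowed. Convergence of Floer theory under flux deformations is Fukaya's trick \cite{Fuk,AbICM}. Lemma \ref{lem:degree} is modeled on \cite{FSS}. The norms of Section \ref{ssec:norms} are the maps to buildings of \cite{KNPS}. The principle that volume concentrates along monomial valuations comes from \cite{KS,BJ}. We also use Abouzaid's generation theorem for non-exact branes, and Appendix \ref{app} explains why its proof applies to them.

\begin{remark}
Theorem \ref{thm:TY} gives an isomorphism in the Fukaya category, as in \cite{Joyce}. It does not give a Hamiltonian isotopy, and it says nothing about mean curvature flow or about the classes in $U\setminus U^\circ$. We treat closed surfaces, rather than the punctured ones of \cite{CN}. We use only the leading term of Floer parallel transport, and we do not compare its corrections with a spectral network.\hfill$\Box$
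\end{remark}

\section{Family Floer for Non-exact Lagrangians}\label{sec:floer}

The goal of this section is to prove Theorem \ref{thm:darboux}. Sections \ref{ssec:branes} and \ref{ssec:functor} set up the Fukaya category and the functor $\ff$. The Floer charts are constructed in Section \ref{ssec:charts}, and the Goldman form is computed in Section \ref{ssec:goldman}.

\subsection{Lagrangians and branes}\label{ssec:branes}
Fix a conformal metric and a spin structure on $C$, and let $\pi:T^*C\to C$ be the projection. We identify the real and holomorphic cotangent bundles so that $\la=\re\la_\C$, and set $\omega=d\la$. Gradings refer to the vertical polarization.

By a \emph{Lagrangian} we mean a closed connected embedded Lagrangian surface in $T^*C$, with a grading and a spin structure. We write $\Gamma=H_1(L,\Z)$. If $L$ has degree $n$ over $C$, then $-\chi(L)=L\cdot L=(2g-2)n^2$. Hence $\Gamma$ has rank
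\begin{equation}\label{eq:N}
N=(2g-2)n^2+2.
\end{equation}

Let $\La$ be the Novikov field over $\C$, with real exponents, variable $T$ and valuation $v$. Let $U_\La$ be its group of elements of valuation zero.

\begin{definition}
An almost complex structure $J$ is \emph{admissible} for $L$ if it tames $\omega$, is cylindrical outside a compact set, and $L$ bounds no non-constant $J$-holomorphic disk. A \emph{brane} is a triple $\bL=(L,J,\rho)$, with $J$ admissible and $\rho\in\Hom(\Gamma,U_\La)$.\hfill$\Box$
\end{definition}

Disks of Maslov index zero in a $4$-manifold have virtual dimension $-1$, and a generic $J$ is admissible. Branes form a $\Z$-graded Fukaya category over $\La$, in which $HF^*(\bL,\bL)\cong H^*(L,\La)$. In its construction, every almost complex structure restricts to $J$ along the boundary components labeled by $\bL$. See \cite[Section 8c]{Sei} for these facts.

Let $L'$ be a Lagrangian $C^1$-close to $L$, with Liouville class $\xi$. Choose a $C^1$-small compactly supported diffeomorphism $\psi$ with $\psi(L)=L'$. Then $\psi_*J$ is admissible for $L'$. We denote the resulting branes by $(L_\xi,\rho)$. Two choices of $(L',\psi)$ differ by a Hamiltonian isotopy and a path of admissible structures, so they give isomorphic branes.

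\begin{definition}
A \emph{Betti Lagrangian} is a closed connected embedded Lagrangian surface $L$ such that $\pi|_L$ has finitely many critical points. We denote by $C_L$ the complement of the critical values. Over $C_L$, the surface $L$ is locally a union of graphs of closed $1$-forms $\alpha_1,\dots,\alpha_n$, and the differences $\alpha_i-\alpha_j$ have no zeros for $i\neq j$.\hfill$\Box$
\end{definition}

This is the closed version of the notion in \cite{CN}, without the requirement of simple branching. Removing the critical points leaves $L$ connected, and every loop can avoid them. Hence the Maslov class of $L$ vanishes, and all the intersection points of $L$ with transverse fibers have the same degree.

Let $B=\bigoplus_{i=1}^nH^0(C,K_C^i)$ be the Hitchin base, which parametrizes the spectral curves $\{\la_\C^n+a_1\la_\C^{n-1}+\dots+a_n=0\}$. Let $B^\circ\sse B$ be the locus of smooth curves. These are connected, so they are Betti Lagrangians, and their sheets $\alpha_i$ are harmonic. The tangent space to $B^\circ$ at $\Sigma$ is $H^0(\Sigma,K_\Sigma)$, which the real part identifies with $H^1(\Sigma,\R)$. Thus the Liouville class is a local coordinate on $B^\circ$, and we always take the flux deformations of a spectral curve to be spectral curves.

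\subsection{The functor $\ff$}\label{ssec:functor}
Let $F_z=T^*_zC$. By \cite{Ab11,Ab12}, the wrapped Floer algebra of $F_z$ is quasi-isomorphic to $\La[\pi_1(C,z)]$. So the complex
\[
\ff(\bL)=CF^*(F_z,\bL)
\]
is an object of the derived category of local systems on $C$, with finite-dimensional cohomology. The parallel transport on its cohomology is given by the continuation maps for a moving fiber, as in \cite[Sections 5.2 and 6.2]{CN}. The following form of Abouzaid's theorem is discussed in Appendix \ref{app}.

\begin{proposition}\label{prop:generation}
For any two branes, $\ff$ induces an isomorphism
\[
HF^*(\bL_0,\bL_1)\cong\Ext^*_{\La[\pi_1(C)]}(\ff(\bL_0),\ff(\bL_1)).
\]
In particular, two branes are isomorphic if their images under $\ff$ are isomorphic.
\end{proposition}

\begin{lemma}\label{lem:degree}
The cohomology of $\ff(\bL)$ is non-zero and is concentrated in a single degree.
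\end{lemma}

\begin{proof}
Let $V^i$ be the cohomology local systems. They are not all zero, since $HF^*(\bL,\bL)\neq0$. By Proposition \ref{prop:generation} there is a spectral sequence
\[
E_2^{p,q}=\bigoplus_iH^p\big(C,\Hom(V^i,V^{i+q})\big)\Longrightarrow H^{p+q}(L,\La).
\]
It has three columns, so the column $p=1$ survives. Suppose that $V^a$ and $V^b$ are non-zero, with $a<b$. By the Euler characteristic, $H^1(C,\Hom(V^b,V^a))$ has dimension at least $2g-2\geq2$. It contributes in degree $1+a-b\leq0$, where the cohomology of $L$ has dimension at most one. This is a contradiction.
\end{proof}

We shift gradings so that $\ff(\bL)$ lies in degree zero. Its rank is then the intersection number of $L$ with a fiber. We orient $L$ accordingly, so that it has degree $n\geq1$.

\subsection{Floer charts}\label{ssec:charts}
A series $f=\sum_{d\in\Gamma}c_dy^d$ with complex coefficients \emph{converges at} $\xi\in\Hom(\Gamma,\R)$ if, for each $c$, only finitely many of its terms have $\xi(d)\leq c$. We then write $v_\xi(f)$ for the least value of $\xi$ on its exponents. For any $\rho$, the series can be \emph{specialized at} $(\xi,\rho)$ by the substitution $y^d\mapsto T^{\xi(d)}\rho(d)$.

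Let $\xi$ be irrational. The series that converge at $\xi$ form a complete valued field $K_\xi$, in which $\C[\Gamma]$ is dense. Let $\cO_\xi\sse K_\xi$ consist of the series that converge at every point of some neighborhood of $\xi$. An element $s\in\cO_\xi$ is \emph{small} if $v_\xi(s)>0$.

\begin{lemma}\label{lem:field}
Let $\xi$ be irrational.
\begin{enumerate}
\item $\cO_\xi$ is a field, and each of its non-zero elements has the form $cy^d(1+s)$ with $s$ small.
\item Given finitely many small elements, there is a basis $t_1,\dots,t_N$ of monomials, with $v_\xi(t_j)>0$, such that all these elements lie in $\C[[t_1,\dots,t_N]]$.
\item Let $d_1,\dots,d_r\in\Gamma$ be linearly independent and let $s_1,\dots,s_r$ be small. There is an automorphism of $K_\xi$ which preserves $\cO_\xi$, preserves leading terms, and sends $y^{d_j}$ to $y^{d_j}(1+s_j)$.
\end{enumerate}
\end{lemma}

\begin{proof}
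An element of $\cO_\xi$ has $\xi(d)\geq c\|d\|$ for all but finitely many of its exponents, for some $c>0$. So the exponents of a small element lie in a closed convex cone on which $\xi$ is positive away from the origin. Geometric and binomial series in a small element are supported in the same cone, which gives (1).

For (2), choose a rational simplicial cone which is a neighborhood of $\xi$ and is positive on all the exponents involved. Subdivide it into unimodular cones. Being irrational, $\xi$ lies in the interior of one of them, and we take the dual basis.

For (3), complete the $d_j$ to a basis of $\Gamma\otimes\mathbb Q$, with $s_j=0$ for $j>r$. Send $y^d$ to $y^d\prod_j(1+s_j)^{q_j}$, where $d=\sum_j q_jd_j$. This map differs from the identity by an operator that shifts exponents by non-zero vectors of a fixed cone. A geometric series inverts it.
\end{proof}

\begin{proposition}[Floer charts]\label{prop:chart}
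Let $J$ be admissible for $L$. There are a neighborhood $U$ of $\xi_L$ and, for each irrational $\xi\in U$, a rank $n$ local system $V_\xi$ on $C$ over $\cO_\xi$, with the following properties.
\begin{enumerate}
\item For all $\xi'$ near $\xi$ and all $\rho$, the specialization of $V_\xi$ at $(\xi',\rho)$ is $\ff(L_{\xi'},\rho)$. If $\xi'$ is irrational, then $V_{\xi'}$ is given by the same matrices as $V_\xi$.
\item $V_\xi\otimes K_\xi$ is the Floer cohomology of the fibers with $L_\xi$, with coefficients in the tautological local system, whose holonomy along $d\in\Gamma$ is $y^d$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $F$ be a fiber, and let $F^w$ be obtained from $F$ by wrapping at infinity. We wrap far enough that the identity and a finite set of generators of $\pi_1(C)$ are represented in $HF^0(F^w,F)$. We take $F,F^w,L$ in general position. Multiplication by the identity class is an isomorphism $HF^*(F,\bL)\to HF^*(F^w,\bL)$. A generator acts on $HF^*(F,\bL)$ by multiplication by its class, followed by the inverse of this isomorphism.

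Thus the local system is determined by finitely many counts of holomorphic strips and triangles $u$ with one side on $L$. Close up that side by fixed paths to a base point, obtaining a class $\partial u\in\Gamma$, and count $u$ with weight $\pm y^{\partial u}$. The Lagrangians $F$ and $F^w$ are exact. Hence the area of $u$ is $\xi_L(\partial u)$, up to terms that depend only on its corners.

For $\xi$ near $\xi_L$, transversality allows us to choose the diffeomorphism $\psi$ taking $L$ to $L_\xi$ so that it preserves $F$ and $F^w$ and is supported near $L$. The finitely many families of almost complex structures in use remain tame after being pushed forward by $\psi$. So $\psi$ identifies the curves counted for $L$ with those counted for $L_\xi$, and the areas of the latter are $\xi(\partial u)$ up to corner terms. By Gromov compactness for $L_\xi$, all the counts converge at $\xi$. Their specializations at $(\xi,\rho)$ are the counts for $(L_\xi,\rho)$, up to rescaling the generators.

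For irrational $\xi$, let $V_\xi$ be the cohomology over the field $\cO_\xi$. A splitting of the complexes involves finitely many elements of $\cO_\xi$, so it specializes at all $\xi'$ near $\xi$. The relations of $\pi_1(C)$ hold in $V_\xi$, because specialization at $(\xi,1)$ embeds $\cO_\xi$ in $\La$.
\end{proof}

We call $U$, together with the local systems $V_\xi$, a \emph{Floer chart}.

\subsection{The Goldman form}\label{ssec:goldman}
Let $V$ be a local system on $C$ over a field $K\supset\C$, with monodromy matrices $M_\gamma$. A derivation $D$ of $K$ has a class $\kappa(D)\in H^1(C,\End V)$, represented by the cocycle $\gamma\mapsto D(M_\gamma)M_\gamma^{-1}$. The Goldman form \cite{Gol} evaluates on two derivations as
\[
\langle D,D'\rangle_V=\int_C\tr\big(\kappa(D)\cup\kappa(D')\big)\in K.
\]
For $a\in H^1(L,\C)$, let $D_a$ be the derivation of $K_\xi$ with $D_ay^d=a(d)y^d$.

\begin{proposition}\label{prop:goldman}
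For all $a,b\in H^1(L,\C)$ we have $\langle D_a,D_b\rangle_{V_\xi}=a\cdot b$, the intersection pairing on $L$.
\end{proposition}

\begin{proof}
Let $\mathcal E$ be a unipotent complex local system on $L$. The counts in Proposition \ref{prop:chart} still converge when they are twisted by $\mathcal E$, since its holonomy has complex entries. This gives an exact functor $\mathcal E\mapsto V(\mathcal E)$ with $V(\C)=V_\xi$.

Let $\mathcal E_a$ be the extension of $\C$ by $\C$ with class $a$. Twisting by $\mathcal E_a$ applies $1+\e D_a$, where $\e^2=0$, to all the counts. So $V(\mathcal E_a)$ is the self-extension of $V_\xi$ with class $\kappa(D_a)$.

Suppose that $a\cdot b=0$. Then $a\cup b=0$, so there is a unipotent local system of rank three whose two consecutive extension classes are $a$ and $b$. Its image is a three-step filtered local system whose consecutive extension classes are $\kappa(D_a)$ and $\kappa(D_b)$. The cup product of these classes therefore vanishes. A bilinear form which vanishes whenever $a\cdot b=0$ is a multiple of the intersection form. Hence $\langle D_a,D_b\rangle=c\,(a\cdot b)$ for some $c\in\cO_\xi$.

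To find $c$, let $\mathcal E$ be a unipotent local system on $C$. The side on $L$ of a continuation strip projects to a path homotopic to the path followed by the fiber. Hence $V(\pi^*\mathcal E)=V_\xi\otimes\mathcal E$, and $\kappa(D_{\pi^*a})=a\cdot\mathrm{id}$ for $a\in H^1(C,\C)$. For $a,b\in H^1(C,\C)$ we obtain
\[
\langle D_{\pi^*a},D_{\pi^*b}\rangle=n\,(a\cdot b)=\pi^*a\cdot\pi^*b,
\]
and thus $c=1$.
\end{proof}

\begin{lemma}\label{lem:irreducible}
Let $V$ be a local system of rank $n$ over a field $K\supset\C$. If the form $\langle\,,\rangle_V$ is non-degenerate on some $N$ derivations of $K$, then $V$ is absolutely irreducible.
\end{lemma}

\begin{proof}
Pass to a finite extension of $K$ over which $V$ has absolutely irreducible composition factors, of ranks $n_1,\dots,n_k$. Derivations extend to this field. In an adapted basis the cocycles $D(M_\gamma)M_\gamma^{-1}$ are block triangular, so $\langle\,,\rangle_V$ is the sum of the forms of the factors. For a factor $V_i$, the space $H^1(C,\End V_i)$ has dimension $(2g-2)n_i^2+2$. So the rank of $\langle\,,\rangle_V$ is at most $\sum_i((2g-2)n_i^2+2)$. For $k\geq2$ this is less than $N$, since $(2g-2)(n^2-\sum_i n_i^2)\geq2k(k-1)$.
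\end{proof}

Theorem \ref{thm:darboux} follows from Lemma \ref{lem:degree}, Propositions \ref{prop:chart} and \ref{prop:goldman}, and Lemma \ref{lem:irreducible}.

\section{Floer Valuations and Spectral Curves}\label{sec:val}

This section attaches to each irrational point of a Floer chart a valuation on the character variety. Section \ref{ssec:val} shows that this valuation essentially determines the chart. Sections \ref{ssec:norms} and \ref{ssec:rigid} show that the valuation of a spectral curve determines the curve.

\subsection{Floer valuations}\label{ssec:val}
Let $X=\Hom(\pi_1(C),\GL_n(\C))/\!\!/\GL_n(\C)$. This variety is irreducible of dimension $N$ \cite{Sim94}, and its coordinate ring is generated by traces \cite{Pro}. Evaluating traces on $V_\xi$ gives a homomorphism $\C[X]\to\cO_\xi$. Let $k\sse\cO_\xi$ be the field generated by its image, and let $\Gamma_k\sse\Gamma$ be the group of leading exponents of the non-zero elements of $k$.

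\begin{lemma}\label{lem:tracefield}
The group $\Gamma_k$ has finite index in $\Gamma$, and $k\cong\C(X)$. There is an automorphism $\phi$ of $K_\xi$, preserving leading terms, such that $\phi^{-1}(k)$ contains $\C[\Gamma_k]$ and consists of series with exponents in $\Gamma_k$.
\end{lemma}

\begin{proof}
Let $d_1,\dots,d_r$ be a basis of $\Gamma_k$, and choose $f_j\in k$ with leading term $y^{d_j}$. Lemma \ref{lem:field}.(3) gives an automorphism $\phi$ with $\phi(y^{d_j})=f_j$. The field $\phi^{-1}(k)$ contains $\C[\Gamma_k]$, and its leading exponents lie in $\Gamma_k$. Each term of a series in $K_\xi$ is preceded by finitely many others. Subtracting these one at a time, we see that all the exponents of an element of $\phi^{-1}(k)$ lie in $\Gamma_k$.

Suppose that $r<N$, and choose $a\neq0$ vanishing on $\Gamma_k$. Then $D=\phi D_a\phi^{-1}$ is a non-zero continuous derivation which kills $k$. It is a $K_\xi$-linear combination of the derivations $D_b$, so $\kappa(D)\neq0$ by Proposition \ref{prop:goldman}. But a first-order deformation of an absolutely irreducible representation with constant traces is trivial. Hence $r=N$. The $f_j$ are algebraically independent, so $\C[X]\to\cO_\xi$ is injective.
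\end{proof}

\begin{definition}
The \emph{Floer valuation} $\vv_\xi$ is the restriction of $v_\xi$ to $\C(X)$. The \emph{index} of $\xi$ is $m(\xi)=[\Gamma:\Gamma_k]$.\hfill$\Box$
\end{definition}

\begin{proposition}\label{prop:compare}
Let $\xi$ and $\xi'$ be irrational points in Floer charts of two Lagrangians $L$ and $L'$ of degree $n$, with lattices $\Gamma$ and $\Gamma'$. Suppose that $\vv_\xi=\vv_{\xi'}$ and $m(\xi')=1$. Then there is an isometric isomorphism $\iota:\cO_{\xi'}\to\cO_\xi$ such that $V_\xi\cong\iota(V_{\xi'})$. It has the form
\begin{equation}\label{eq:iota}
\iota(y^d)=c(d)\,y^{A(d)}(1+s_d),
\end{equation}
where $c(d)\in\C^*$, the $s_d$ are small, and $A:\Gamma'\to\Gamma$ is an isomorphism which preserves the intersection pairings and satisfies $\xi\circ A=\xi'$.
\end{proposition}

\begin{proof}
Choose $f_1,\dots,f_N\in\C(X)$ whose values on $V_{\xi'}$ have leading terms $y^{d_j}$, for a basis $d_j$ of $\Gamma'$. Let $c_jy^{e_j}$ be the leading terms of their values on $V_\xi$, and set $A(d_j)=e_j$. The equality of the valuations gives $\xi\circ A=\xi'$, so $A$ is injective. Compose the monomial map $y^{d_j}\mapsto c_jy^{e_j}$ with automorphisms from Lemma \ref{lem:field}.(3) on both sides. This gives an isometric embedding $\iota$ of the form \eqref{eq:iota} with $\iota(f_j(V_{\xi'}))=f_j(V_\xi)$.

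Let $f\in\C[X]$. By Lemma \ref{lem:tracefield}, there are Laurent polynomials $p_l$ such that $\vv_{\xi'}(f-p_l(f_1,\dots,f_N))\to\infty$. The same holds for $\vv_\xi$, and therefore $\iota(f(V_{\xi'}))=f(V_\xi)$. So $V_\xi$ and $\iota(V_{\xi'})$ have the same traces. They are absolutely irreducible, and hence isomorphic.

Finally, \eqref{eq:iota} shows that $D_a\iota(y^d)/\iota(y^d)=a(A(d))$ up to small terms. We apply Proposition \ref{prop:goldman} to both sides of $V_\xi\cong\iota(V_{\xi'})$ and compare constant terms. This gives $a\cdot b=A^*a\cdot A^*b$. Both pairings are unimodular of rank $N$, so $A$ is an isomorphism, and then so is $\iota$.
\end{proof}

\subsection{Norms from Betti Lagrangians}\label{ssec:norms}

\begin{definition}\label{def:norm}
Let $L$ be a Betti Lagrangian and let $V$ be a rank $n$ local system on $C$ over a valued field $(K,v)$. An \emph{$L$-norm} on $V$ is a family of valuations $w_z$ on the stalks $V_z$, for $z\in C_L$, with the following property. Near each point there are a flat basis $e_1,\dots,e_n$ and primitives $f_i$ of the sheets $\alpha_i$ such that
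\[
w_z\Big(\sum_ia_ie_i\Big)=\min_i\big(v(a_i)+f_i(z)\big).
\]
Such a basis is said to be \emph{adapted}.\hfill$\Box$
\end{definition}

If $e_j=\sum_ig_{ij}e_i'$ relates two adapted bases, then
\begin{equation}\label{eq:transition}
v(g_{ij})+f_i'(z)-f_j(z)\geq0
\end{equation}
on their common domain, and the inverse matrix satisfies the corresponding inequalities. For $i\neq j$ the left-hand side has no critical points, so the inequality is strict. It follows that equality holds for $i=j$. It also follows that the entries $g_{ii}$ form a cocycle on $L\cap\pi^{-1}(C_L)$ with values in $K^*/(1+\mathfrak m)$, where $\mathfrak m=\{v>0\}$. We call the holonomy of this cocycle the \emph{leading holonomy} of the norm. Both notions are compatible with isometric extensions of the field.

\begin{proposition}\label{prop:floernorm}
Let $L$ be a Betti Lagrangian. For every brane $\bL$ on $L$, the local system $\ff(\bL)$ has an $L$-norm. If $\xi=\xi_L$ is irrational, then $V_\xi\otimes K_\xi$ has an $L$-norm whose leading holonomy along a loop of class $d$ is $\pm y^d$.
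\end{proposition}

\begin{proof}
Let $\mathcal L$ be the tautological local system over $K_\xi$ in the second case, and its specialization at $(\xi_L,\rho)$ in the first. In both cases its holonomy along $d$ has valuation $\int_d\la$. We can therefore put valuations on the stalks of $\mathcal L$ such that transport along a path $a$ adds $\int_a\la$.

For $z\in C_L$, all the points of $L\cap F_z$ have the same degree. So the Floer differential vanishes and $V_z=\bigoplus_{p\in L\cap F_z}\mathcal L_p$. Let $w_z$ be the valuation for which this sum is orthogonal.

Consider a continuation strip $u$ for a path $\gamma$ in $C$. Its contribution to the parallel transport shifts valuations by the integral of $\la$ along its side on $L$. By Stokes' theorem, this integral equals the energy of $u$ plus a Hamiltonian term of size $O(\mathrm{length}\,\gamma)$. For a constant path there is no such term. A change of the auxiliary data at $z$ therefore acts as the identity plus terms of positive valuation, and $w_z$ is well defined.

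Fix $z\in C_L$ and regular data at $z$. Let $\delta>0$ be smaller than the energy of every non-constant strip for these data. For $z'$ near $z$, take the short path from $z$ to $z'$, with regular data close to the constant ones. By Gromov compactness, the continuation strips of energy less than $\delta$ are close to constant strips. Constant strips are regular, so there is exactly one such continuation strip for each $p\in L\cap F_z$. Its side on $L$ is homotopic to the lift of the path at $p$.

Thus the transport from $V_z$ to $V_{z'}$ is the diagonal transport in $\mathcal L$, up to signs, plus terms that shift valuations by at least $\delta/2$. For $z'$ close enough to $z$, the diagonal terms shift valuations by less than $\delta/4$ in absolute value. So the flat extension of a basis of the lines $\mathcal L_p$ is adapted, and the leading holonomy is that of $\mathcal L$ up to sign.
\end{proof}

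\subsection{Rigidity for spectral curves}\label{ssec:rigid}

\begin{lemma}[Maximum principle]\label{lem:max}
Let $\Sigma$ and $\Sigma'$ be smooth spectral curves. Suppose that a local system has both a $\Sigma$-norm and a $\Sigma'$-norm. Then $\Sigma=\Sigma'$, and the two norms have the same leading holonomy.
\end{lemma}

\begin{proof}
For $z\in C_\Sigma\cap C_{\Sigma'}$, let $\ell(z)$ be the minimum of $w_z'(x)-w_z(x)$ over the non-zero vectors $x$. In terms of adapted bases related by $e_j=\sum_ig_{ij}e_i'$,
\[
\ell(z)=\min_{i,j}\big(v(g_{ij})+f_i'(z)-f_j(z)\big).
\]
The functions on the right are harmonic, so $\ell$ is superharmonic. Their gradients are bounded, so $\ell$ is bounded and extends across the finitely many missing points. Since $C$ is closed, $\ell$ is constant.

A harmonic function that attains its minimum is constant. Hence $\alpha_i'=\alpha_j$ on an open set, for some $i$ and $j$. The irreducible curves $\Sigma$ and $\Sigma'$ thus share an open subset, and so they coincide.

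Now only the diagonal entries can attain the minimum. The set of points of $\Sigma\cap\pi^{-1}(C_\Sigma)$ at which the corresponding diagonal entry attains it is open, closed and non-empty. So all the diagonal entries attain it, and they define an isomorphism between the two cocycles with values in $K^*/(1+\mathfrak m)$.
\end{proof}

A valuation on $\C(X)$ is said to be \emph{spectral} if it is the Floer valuation of a smooth spectral curve with irrational Liouville class, for some admissible almost complex structure.

\begin{corollary}\label{cor:spectral}
A smooth spectral curve with irrational Liouville class has index one. Distinct such curves have distinct Floer valuations.
\end{corollary}

\begin{proof}
Let $\chi$ be a character of $\Gamma/\Gamma_k$. It acts on $K_\xi$ by $y^d\mapsto\chi(d)y^d$. With $\phi$ as in Lemma \ref{lem:tracefield}, the isometry $\tau=\phi\chi\phi^{-1}$ fixes all the traces of $V=V_\xi\otimes K_\xi$. Hence $\tau(V)\cong V$. By Proposition \ref{prop:floernorm}, $V$ and $\tau(V)$ have $\Sigma$-norms whose leading holonomies differ by $\chi$. Lemma \ref{lem:max} gives $\chi=1$, so the index is one.

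If $\Sigma$ and $\Sigma'$ have the same Floer valuation, then Proposition \ref{prop:compare} identifies their local systems. Propositions \ref{prop:floernorm} and Lemma \ref{lem:max} then give $\Sigma=\Sigma'$.
\end{proof}

Each spectral valuation therefore has a well-defined \emph{curve} in $B^\circ$.

\section{Volumes in the Character Variety}\label{sec:volume}

The goal of this section is Proposition \ref{prop:saturation}, which says that almost every Floer valuation is spectral. Section \ref{ssec:hitchin} gives an upper bound for a volume in $X$. Section \ref{ssec:tubes} shows that each Floer chart contributes a definite amount to that volume. The two are compared in Section \ref{ssec:saturation}.

\subsection{The upper bound}\label{ssec:hitchin}
Let $X^{irr}\sse X$ be the locus of irreducible representations, and let $\mu$ be the Liouville measure of its Goldman form. We normalize $\mu$ by the same constant in all cases. The constant is chosen so that a unimodular form $\sum_j d\log y_j\wedge d\log y_{j+N/2}$ on $(\C^*)^N$ gives the measure $\prod_jd\log|y_j|\,d\arg y_j$.

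For a lattice $\Gamma$, we write $|A|$ for the Lebesgue measure of $A\sse\Hom(\Gamma,\R)$, normalized by the dual lattice. In the coordinate given by the Liouville class, this defines a measure $\nu$ on $B^\circ$. We extend $\nu$ by zero to $B$, and we define $E$ on all of $B$ by counting sheets with multiplicity.

A Hermitian metric on a flat bundle is an equivariant map from the universal cover of $C$ to $\GL_n(\C)/\mathrm U(n)$. We give this non-positively curved space the invariant metric which restricts to $\sum_i df_i^2$ on the matrices $\mathrm{diag}(e^{-2f_i})$. For $x\in X^{irr}$, let $e(x)$ be the infimum of $\int_C|dH|^2$ over all Lipschitz Hermitian metrics $H$ on the corresponding flat bundle.

\begin{proposition}\label{prop:upper}
For all $s,R>0$,
\[
\mu\{x\in X^{irr}:e(x)\leq sR^2\}\leq(2\pi R)^N\,\nu\{E\leq s\}<\infty.
\]
\end{proposition}

\begin{proof}
We use the non-abelian Hodge correspondence \cite{Cor,Don,Hit1,Sim92}. The infimum $e(x)$ is attained by a harmonic metric. For this metric the flat connection is a unitary connection plus $\frac12(\Phi+\Phi^*)$, where $\Phi$ is the Higgs field of a stable Higgs bundle of degree zero. Let $h(x)\in B$ be the spectral curve of $\Phi$. The Hilbert--Schmidt norm of a matrix is at least the Euclidean norm of its vector of eigenvalues. Hence
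\begin{equation}\label{eq:schur}
E(h(x))\leq\int_C\big|\tfrac12(\Phi+\Phi^*)\big|^2=e(x).
\end{equation}

We claim that $h_*\mu=(2\pi)^N\nu$. The Goldman form and the Dolbeault form $\int_C\tr(\delta\Phi\wedge\delta\bar\partial)$ are, up to universal constants, the holomorphic symplectic forms of two complex structures of one hyperk\"ahler metric. So $\mu$ is the Liouville measure of the Dolbeault form, multiplied by a constant that depends only on $N$.

The preimage of $B\setminus B^\circ$ is a proper analytic subset, and has measure zero. Over $\Sigma\in B^\circ$, the fiber of $h$ is a component of the Picard variety of $\Sigma$, and it is Lagrangian \cite{Hit2,BNR}. Its tangent space is $H^1(\Sigma,\cO_\Sigma)$. Represent a vector in this space by a $(0,1)$-form $\beta$ on $\Sigma$ supported away from the ramification. Then $\delta\Phi=0$, and $\delta\bar\partial$ is diagonal in the eigenbasis of $\Phi$. The Dolbeault form pairs this vector with a variation $\delta\la_\C\in H^0(\Sigma,K_\Sigma)$ of the curve by $\int_\Sigma\delta\la_\C\wedge\beta$.

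This is the same pairing as for Higgs bundles of rank one on $\Sigma$, so the density of $h_*\mu$ at $\Sigma$ is the same as in that case. In rank one on $\Sigma$, the character variety is $(\C^*)^N$. The functions $\log|y_j|$ are, up to sign, the periods of $\re\Phi$, and the $\arg y_j$ parametrize the Jacobian. The claim follows from the normalization of $\mu$.

Dilating the fibers of $T^*C$ by $R$ multiplies $E$ by $R^2$ and $\nu$ by $R^N$. Together with \eqref{eq:schur} and the claim, this gives the inequality.

For finiteness, $E$ bounds $\int_C|a_i|^{2/i}$ for each coefficient $a_i$, so $\{E\leq s\}$ is compact. The computation above applies equally to Higgs bundles of degree prime to $n$. Their moduli space is smooth and its Hitchin map is proper \cite{Nit}. Hence $\nu$ is finite on compact sets.
\end{proof}

\subsection{Complex points near a Floer chart}\label{ssec:tubes}
The series in a Floer chart need not converge over the complex numbers. The next lemma circumvents this by approximating them.

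\begin{lemma}\label{lem:tube}
Let $\xi$ be an irrational point of a Floer chart of degree $n$. There is a number $s(\xi)<\infty$, which can be taken to be $E(L_\xi)$ if $L_\xi$ is a Betti Lagrangian, with the following property. For each $s>s(\xi)$ there is a neighborhood $W$ of $\xi$ such that, for any compact set $A\sse W$ of irrational points and any finite set $S\sse\C[X]\setminus\{0\}$, there are measurable sets $A_R\sse X^{irr}$, for $R$ large, satisfying:
\begin{enumerate}
\item[(a)] $\liminf_{R\to\infty}(2\pi R)^{-N}\mu(A_R)\geq|A|/m(\xi)$.
\item[(b)] $e\leq sR^2$ on $A_R$.
\item[(c)] For each $x\in A_R$ there is $\xi'\in A$ such that $-R^{-1}\log|f(x)|=\vv_{\xi'}(f)+o(1)$ for all $f\in S$. The error is uniform in $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
{\bf Step 1: choices.} Fix matrices over $\cO_\xi$ for the monodromy of $V_\xi$ along generators of $\pi_1(C)$ and their inverses. Fix $p_1,\dots,p_N\in\C(X)$ whose leading exponents on $V_\xi$ form a basis of $\Gamma_k$, and write each as a quotient of elements of $\C[X]$.

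If $L_\xi$ is a Betti Lagrangian, we make further choices, depending on small numbers $\delta,\e>0$ to be fixed in Step 4. Let $C_\delta$ be the complement of the open disks of radius $\delta$ around the critical values. By Proposition \ref{prop:floernorm}, we can cover $C_\delta$ by finitely many disks with adapted bases of $V_\xi\otimes K_\xi$, each defined on a slightly larger disk. Fix a partition of unity for this cover. A sufficiently small perturbation of these bases preserves the inequalities \eqref{eq:transition}. Since $\cO_\xi$ is dense in $K_\xi$, we may take the bases to be defined over $\cO_\xi$.

We have now chosen finitely many elements of $\cO_\xi$, among which we include the entries of the bases, of their inverses and of the transition matrices. By Lemma \ref{lem:field}, there are monomial coordinates $t_1,\dots,t_N$ in which each non-zero one is a monomial times a unit of $\C[[t]]$. Let $W$ be a small convex neighborhood of $\xi$, on whose closure all the $t_j$ have positive valuation. In the Betti case, we take $W$ so small that \eqref{eq:transition} holds for $v_{\xi'}$ up to an error $\e$, for all $\xi'\in W$.

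\medskip
{\bf Step 2: approximation.} Let $A$ and $S$ be given. After clearing monomial denominators, the monodromy matrices are a solution in $\C[[t]]$ of finitely many polynomial equations, which express the relations of $\pi_1(C)$. By Artin's theorem \cite{Art}, there is a solution in convergent power series that agrees with it to any prescribed order. This gives a holomorphic family $\widetilde V_t$ of representations, for small $t\in(\C^*)^N$. In the Betti case, we truncate the entries of the bases at a high order as well. Consider the tubes
\[
\mathcal T_R(A)=\{t\in(\C^*)^N:-R^{-1}\log|t|\in A\},
\]
and likewise $\mathcal T_R(W)$. For large $R$, they lie in the domain of convergence.

Let $q$ be any one of finitely many polynomial expressions in the matrices, the bases, their inverses and their logarithmic derivatives. Let $\tilde q(t)$ be its value on the approximation. If the order of approximation is high enough, then on $\mathcal T_R(W)$ the function $\tilde q$ differs from a fixed truncation of the formal series $q$ by $O(e^{-cR})$, with $c$ as large as we wish. Write $\xi'=-R^{-1}\log|t|$. It follows that
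\begin{equation}\label{eq:size}
|\tilde q(t)|=O\big(e^{-Rv_{\xi'}(q)}\big)
\end{equation}
for $q\neq0$, while for $q=0$ we can impose any prescribed exponential bound. Moreover, on a compact set of $\xi'$ where $q$ has a unique leading term, $\tilde q$ is asymptotic to that term with exponentially small relative error.

Let $A_R$ be the set of irreducible representations $\widetilde V_t$ with $t\in\mathcal T_R(A)$. Every non-zero series has a unique leading term at each point of $A$, because these points are irrational. This gives (c).

\medskip
{\bf Step 3: volume.} By Proposition \ref{prop:goldman}, the Goldman form of the family $\widetilde V_t$ equals the intersection form in the coordinates $\log t_j$, up to exponentially small terms. By Lemma \ref{lem:irreducible}, applied over the field of meromorphic functions, $\widetilde V_t$ is irreducible outside a set of measure zero. So the pull-back of $\mu$ gives $\mathcal T_R(A)$ the mass $(1+o(1))(2\pi R)^N|A|$.

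In logarithmic coordinates on $\mathcal T_R(W)$, the map $(p_1,\dots,p_N)$ is exponentially $C^1$-close to a monomial map of degree $m(\xi)$. Since $W$ is convex, it is injective on the universal cover of the tube, and hence at most $m(\xi)$-to-one on the tube. The map $t\mapsto\widetilde V_t\in X$ is therefore at most $m(\xi)$-to-one. This gives (a).

\medskip
{\bf Step 4: energy.} In general, \eqref{eq:size} bounds the monodromy matrices by $e^{cR}$, where $c$ depends only on the valuations of their entries at $\xi$. Lift a triangulation of $C$ to the universal cover. Map the vertices in a fundamental domain to the standard Hermitian metric, extend equivariantly, and fill in by geodesic coning. The result is a Hermitian metric with Lipschitz constant $O(cR)$. This gives (b) for some finite $s(\xi)$.

Now let $L_\xi$ be a Betti Lagrangian. On each disk $D$ of the cover, let $H_D$ be the metric for which the chosen basis is orthogonal, with $|e_i|=e^{-Rf_i}$. For a tangent vector $u$ we have
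\[
|dH_D(u)|^2=R^2\sum_i\alpha_i(u)^2.
\]
By \eqref{eq:transition} and \eqref{eq:size}, two of these metrics are at distance $O(\e R+1)$ where both are defined. Let $H$ be their barycenter, weighted by the partition of unity. In a non-positively curved space, the barycenter is $1$-Lipschitz for the Wasserstein distance $W_1$ \cite{Stu}. Hence, on $C_\delta$,
\[
|dH(u)|\leq R\Big(\sum_i\alpha_i(u)^2\Big)^{1/2}+c_\delta(\e R+1)|u|,
\]
where $c_\delta$ does not depend on $\e$.

The sheets $\alpha_i$ are bounded. So if $\e$ is small relative to $\delta$ and $R$ is large, then $H$ is $c'R$-Lipschitz along the boundary of each removed disk, with $c'$ independent of $\delta$. The flat bundle is trivial over that disk. Geodesic coning extends $H$ over it with Lipschitz constant $O(R)$, and so with energy $O(\delta^2R^2)$. Altogether,
\[
e(\widetilde V_t)\leq R^2\big(E(L_\xi)+O(\delta^2)+O_\delta(\e)+o(1)\big).
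\]
Given $s>E(L_\xi)$, we choose first $\delta$ and then $\e$ so that (b) holds.
\end{proof}

\subsection{Spectral curves fill the volume}\label{ssec:saturation}

\begin{proposition}\label{prop:saturation}
Let $\xi$ be an irrational point of a Floer chart, and let $s>s(\xi)$. For almost every $\xi'$ near $\xi$, the valuation $\vv_{\xi'}$ is spectral and its curve satisfies $E<s$.
\end{proposition}

\begin{proof}
Let $W$ be given by Lemma \ref{lem:tube}. Call an irrational point of $W$ \emph{good} if it satisfies the conclusion. At a good point, Corollary \ref{cor:spectral} and Proposition \ref{prop:compare} identify the chart with that of a spectral curve. The identification converges in a neighborhood, so the good points form an open subset of the irrational points, and in particular a measurable set.

Suppose that the proposition fails. Then there is a compact set $A_0\sse W$ of irrational points, none of them good, with $|A_0|>0$. Fix $\e$ with $0<\e<|A_0|/m(\xi)$.

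The level set $\{E=s\}$ has $\nu$-measure zero, by homogeneity. So the smooth curves with irrational Liouville class and $E<s$ have full measure in $\{E\leq s\}$. For each such curve $\Sigma$, choose an admissible almost complex structure and apply Lemma \ref{lem:tube} with the same $s$. This is possible since $s>E(\Sigma)$. We obtain a neighborhood $W_\Sigma$, which we regard as an open subset of $B^\circ\cap\{E<s\}$. By Corollary \ref{cor:spectral}, the index in (a) is one.

By Proposition \ref{prop:upper} the measure $\nu\{E\leq s\}$ is finite. By inner regularity, there are finitely many disjoint compact sets $A_1,\dots,A_l\sse B^\circ$ of curves with irrational Liouville class, each contained in some $W_\Sigma$, such that
\[
\sum_{i=1}^l|A_i|>\nu\{E\leq s\}-\e.
\]

Points in different sets $A_0,A_1,\dots,A_l$ have different Floer valuations. For $A_i$ and $A_j$ with $i,j\geq1$ this is Corollary \ref{cor:spectral}, and for $A_0$ it holds because no point of $A_0$ is good. For a fixed $f\in\C[X]\setminus\{0\}$, the number $\vv_{\xi'}(f)$ depends continuously on $\xi'\in A_i$. By compactness, there is a finite set $S\sse\C[X]\setminus\{0\}$ such that the maps $\xi'\mapsto(\vv_{\xi'}(f))_{f\in S}$ send $A_0,\dots,A_l$ to pairwise disjoint compact subsets of $\R^S$.

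Apply Lemma \ref{lem:tube} to each $A_i$, with this set $S$. By (c), the sets $A_{i,R}$ are pairwise disjoint for large $R$. By (b), they all lie in $\{e\leq sR^2\}$. By (a),
\[
\liminf_{R\to\infty}\frac{\mu\{e\leq sR^2\}}{(2\pi R)^N}\ \geq\ \frac{|A_0|}{m(\xi)}+\sum_{i=1}^l|A_i|\ >\ \nu\{E\leq s\}.
\]
This contradicts Proposition \ref{prop:upper}.
\end{proof}

\section{From Lagrangians to Spectral Curves}

We now prove the two remaining results of the introduction.

\subsection{Proof of Theorem \ref{thm:TY}}
The statement on the degree follows from Lemma \ref{lem:degree}. Let $U$ be a Floer chart of $L$. The irrational points have full measure in $U$, and countably many of the neighborhoods in Proposition \ref{prop:saturation} cover them. So almost every $\xi\in U$ is irrational and has a spectral Floer valuation.

Fix such a point $\xi$. Let $\Sigma$ be the curve of $\vv_\xi$, with the admissible almost complex structure that realizes this valuation, and let $\xi_\Sigma$ be its Liouville class. By Corollary \ref{cor:spectral} and Proposition \ref{prop:compare}, there is an isomorphism
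\begin{equation}\label{eq:final}
V_\xi\cong\iota(V_{\xi_\Sigma})
\end{equation}
over $\cO_\xi$, with $\iota$ as in \eqref{eq:iota}. It involves finitely many series. Hence $\xi$ has a neighborhood $U_\xi$ on which all of them converge, and on which the $s_d$ have positive valuation for $d$ in a basis.

Let $\xi'\in U_\xi$, not necessarily irrational, and let $\rho\in\Hom(\Gamma,U_\La)$. The composition of $\iota$ with specialization at $(\xi',\rho)$ is specialization at $(\xi'\circ A,\rho')$, where
\[
\rho'(d)=c(d)\,\rho(A(d))\,\big(1+s_d(\xi',\rho)\big)\in U_\La.
\]
After shrinking $U_\xi$, the class $\xi'\circ A$ is the Liouville class of a smooth spectral curve $\Sigma_{\xi'}$ near $\Sigma$. By Proposition \ref{prop:chart}, the specialization of \eqref{eq:final} is an isomorphism
\[
\ff(L_{\xi'},\rho)\cong\ff(\Sigma_{\xi'},\rho').
\]
By Proposition \ref{prop:generation}, the branes $(L_{\xi'},\rho)$ and $(\Sigma_{\xi'},\rho')$ are isomorphic.

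Let $U^\circ$ be the union of the neighborhoods $U_\xi$. It is open and has full measure, and we have proved (i). Isomorphic branes have isomorphic images under $\ff$, so (ii) follows from Proposition \ref{prop:floernorm} and Lemma \ref{lem:max}. In particular, $\Sigma_{\xi'}$ does not depend on the choice of a neighborhood $U_\xi$ containing $\xi'$. On each $U_\xi$, the curve $\Sigma_{\xi'}$ has Liouville class $\xi'\circ A$, so it depends continuously on $\xi'$. The properties of $A$ in Proposition \ref{prop:compare} give (iii).\hfill$\Box$

\subsection{Proof of Theorem \ref{thm:dirichlet}}
Let $\xi\in U^\circ$, suppose that $L_\xi$ is a Betti Lagrangian, and let $s>E(L_\xi)$. Every class in $H^1(L_\xi,\R)$ is represented by a closed $1$-form that vanishes near the critical points of $\pi$. Translating $L_\xi$ along the fibers by small such forms gives flux deformations which are Betti Lagrangians, and $E$ varies continuously among them.

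So there are irrational points $\xi'$, arbitrarily close to $\xi$, with $s(\xi')<s$. By Proposition \ref{prop:saturation}, there are points $\xi''$ arbitrarily close to $\xi$ whose Floer valuation is spectral, with a curve satisfying $E<s$. By the previous proof and Theorem \ref{thm:TY}.(ii), this curve is $\Sigma_{\xi''}$. Continuity gives $E(\Sigma_\xi)\leq s$, and hence $E(\Sigma_\xi)\leq E(L_\xi)$.

Now let $L=\varphi(\Sigma)$ be a Betti Lagrangian, where $\Sigma$ is a smooth spectral curve and $\varphi$ is a compactly supported Hamiltonian diffeomorphism. Equip $L$ with the push-forward of an admissible structure for $\Sigma$. The flux deformations of $L$ are then the images under $\varphi$ of the spectral curves near $\Sigma$. So the conclusions of Theorem \ref{thm:TY} hold on a full neighborhood of $\xi_L$, with $\Sigma_{\xi_L}=\Sigma$. The argument above gives $E(\Sigma)\leq E(L)$.\hfill$\Box$

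\appendix

\section{Generation with non-exact boundary conditions}\label{app}

This appendix explains how Proposition \ref{prop:generation} follows from Abouzaid's work. Let $F$ be a cotangent fiber and $\mathcal W=CW^*(F,F)$ its wrapped Floer algebra. The following two results are proved in \cite{Ab11,Ab12}.
\begin{enumerate}
\item $\mathcal W$ is quasi-isomorphic to the algebra of chains on the based loop space of $C$. Since $C$ is aspherical, this is the group algebra of $\pi_1(C)$.
\item The open-closed map $OC:HH_*(\mathcal W)\to SH^{*+2}(T^*C)$ contains the unit in its image.
\end{enumerate}
Both statements involve only the exact Lagrangian $F$. They remain true over $\La$, after rescaling generators by their actions.

The generation criterion \cite{Ab10} deduces from (2) that another object $\bL$ is a summand of a twisted complex built from $F$. It uses the unital closed-open map $CO:SH^*(T^*C)\to HF^*(\bL,\bL)$ and the Cardy relation. This relation states that $CO\circ OC$ factors, up to sign, through the composition map
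\[
H^*\big(CF^*(F,\bL)\otimes_{\mathcal W}CF^*(\bL,F)\big)\longrightarrow HF^*(\bL,\bL).
\]
Ritter and Smith \cite{RS} construct these maps and prove the relation over the Novikov field, using Hamiltonians that are linear at infinity and allowing non-exact monotone Lagrangians. Abouzaid and Diogo \cite{AD} use the resulting generation statement in cotangent bundles of spheres.

For a brane $\bL=(L,J,\rho)$, we use the moduli spaces of \cite{RS}, with almost complex structures that restrict to $J$ along the boundary components labeled by $L$. Perturbations in the interior of the domain suffice for transversality, as in \cite[Section 8c]{Sei}. Three points need to be checked.
\begin{enumerate}
\item[(a)] \emph{Bubbling.} There are no holomorphic spheres, since $\omega$ is exact. There are no disks on $F$, since $F$ is exact, and none on $L$, since $J$ is admissible. So in each energy range, the moduli spaces of dimension at most one are compact up to breaking and degeneration of the domain. Controlling bubbles is the role of monotonicity in \cite{RS}.
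\item[(b)] \emph{Escape to infinity.} The Lagrangian $L$ is compact and $J$ is cylindrical at infinity. The maximum principle on the end involves only $F$, and is unchanged.
\item[(c)] \emph{Convergence.} With linear Hamiltonians, each operation with fixed inputs takes values in finitely many finite-dimensional Floer complexes. Each coefficient converges in $\La$ by Gromov compactness. The Hochschild cycle in (2) is a finite sum, so no further completion is needed.
\end{enumerate}
The boundary strata of the one-dimensional moduli spaces are thus the same as in the exact case, and they give the same identities. It follows that each brane is a summand of a twisted complex built from $F$. The functor $CF^*(F,\cdot)$ to $\mathcal W$-modules is cohomologically fully faithful on such summands. Together with (1), this is Proposition \ref{prop:generation}.

\begin{remark}
Proposition \ref{prop:generation} is used twice: in Lemma \ref{lem:degree}, and in the last step of the proof of Theorem \ref{thm:TY}.(i). For a Betti Lagrangian, Lemma \ref{lem:degree} is immediate from the gradings. In that case the isomorphism $\ff(L_\xi,\rho)\cong\ff(\Sigma_\xi,\rho')$, and all of Theorems \ref{thm:darboux} and \ref{thm:dirichlet}, are independent of this appendix.\hfill$\Box$
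\end{remark}

\end{document}
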